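\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\id}{\operatorname{id}}
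\newcommand{\Step}[2]{\par\medskip\noindent\textbf{Step #1}: \emph{#2}\enspace}

\begin{document}

\title[Unobstructed Covers of $\PP^2$ are Holomorphic]
{Unobstructed Post-Critically Finite Covers of $\PP^2$ are Holomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a branched self-covering of the complex projective plane whose post-critical set is an algebraic curve $D$. On each periodic component of $D$, an iterate of $f$ restricts to a post-critically finite branched covering of a real surface. Assume that $f$ has no exceptional point and that none of these return maps is of Latt\`es type. We prove that $f$ is realized by a holomorphic endomorphism of $\PP^2$ if and only if no return map has a Thurston obstruction. The endomorphism is then unique up to conjugacy, and Thurston's algorithm converges to it. This extends Thurston's topological characterization of rational functions to two complex variables.
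\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of post-critically finite (PCF) rational functions rests on a theorem of Thurston~\cite{DH}. Apart from maps of Latt\`es type, a PCF branched covering of the sphere is equivalent to a rational function exactly when it has no obstructing multicurve, and the rational function is then unique. The theorem describes PCF maps in purely topological terms.

PCF endomorphisms of $\PP^n$ were introduced by Forn{\ae}ss and Sibony~\cite{FS}. Ingram, Ramadas and Silverman~\cite{IRS} showed that for $n\ge2$ and degree at least three, those of tail-length at most two are not Zariski dense. Gauthier, Taflin and Vigny~\cite{GTV} removed the restrictions on tail-length and degree. The dynamics of a given PCF map is now well understood~\cite{As,Le,SZ1,SZ2}, rigidity has been proved for certain polynomial maps~\cite{In}, and Koch~\cite{Ko} has built examples out of the one-variable theory. All of this work concerns maps that are already holomorphic. We know of no earlier criterion, in dimension $n\ge2$, for a topological map to be holomorphic. The purpose of this paper is to prove one for $n=2$.

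We work over $\CC$ and write $\End_d^2$ for the space of morphisms $\PP^2\to\PP^2$ of algebraic degree $d\ge2$.

\begin{definition}
Let $D\subset\PP^2$ be a reduced algebraic curve. A \emph{marking} is a homeomorphism $\phi$ of $\PP^2$, acting trivially on homology, such that $\phi(D)$ is algebraic. A \emph{Thurston map} $(f,D)$ is a map $f=g\circ h$ with $f(D)\subset D$, where $h$ is a marking and $g\in\End_d^2$ has its branch locus in $D$. It is \emph{non-exceptional} if every point of $\PP^2$ has an iterated preimage outside $D$.
\end{definition}

The factorization $f=g\circ h$ is no restriction. Every topological branched covering of $\PP^2$ whose post-critical set is an algebraic curve, and which multiplies $H_2(\PP^2,\ZZ)$ by an integer $d\ge2$, has this form; see the proof of Lemma~\ref{lem:pullback}. For holomorphic $f$, being non-exceptional means that there is no non-empty totally invariant proper algebraic subset.

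\begin{definition}
Let $C$ be a component of $D$ of period $p$. We mark on its normalization $\tilde C$ the points lying over $\Sing D$. Then $f^p$ induces a branched covering $\tilde C\to\tilde C$ of degree $d^p$, for which the marked set is forward invariant and contains the critical values. We call it a \emph{return map} of $f$. It is of \emph{Latt\`es type} if $\tilde C$ is a torus, or if $\tilde C$ is a sphere and the orbifold of the map has signature $(2,2,2,2)$.
\end{definition}

A return map that is not of Latt\`es type is a marked Thurston map of the sphere in the classical sense. It is \emph{obstructed} if some multicurve in the complement of the marked points has a Thurston matrix of spectral radius at least~$1$.

\begin{definition}\label{def:realize}
Let $(f,D)$ be a Thurston map and let $g\in\End_d^2$.
\begin{enumerate}
\item[(a)] We say that $g$ \emph{realizes} $f$ if there are markings $\chi_0,\chi_1,\ldots$ with $\chi_m\circ f=g\circ\chi_{m+1}$, whose restrictions to $D$ have the same image and are isotopic relative to $\Sing D$.
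\item[(b)] We say that $f$ is \emph{Thurston equivalent} to $g$ if there are markings $\chi,\psi$ with $\chi\circ f=g\circ\psi$ that are isotopic as homeomorphisms of pairs $(\PP^2,D)\to(\PP^2,\chi(D))$.
\end{enumerate}
\end{definition}

In both cases $g$ is PCF, and (b) implies (a) by lifting the isotopy. Every marking $\phi$ has a \emph{pull-back} $\sigma\phi$, unique up to $\PGL_3$, for which $\phi\circ f\circ(\sigma\phi)^{-1}$ is holomorphic. \emph{Thurston's algorithm} is the sequence of endomorphisms
\[
g_m=(\sigma^m\phi)\circ f\circ(\sigma^{m+1}\phi)^{-1}.
\]
We call $f$ \emph{tame} if some marking is joined to its pull-back by a path of markings. Tameness is plainly necessary for (b). Its analogue on the sphere always holds, since the orientation-preserving homeomorphisms of the sphere form a connected group.

\begin{theorem}\label{thm:main}
Let $(f,D)$ be a non-exceptional Thurston map of $\PP^2$ with no return map of Latt\`es type.
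\begin{enumerate}
\item[\textup{(a)}] The map $f$ is realized by an endomorphism $g$ if and only if none of its return maps is obstructed.
\item[\textup{(b)}] In that case $g$ is unique up to conjugation by $\PGL_3$. For every initial marking, the pull-backs can be normalized so that $g_m\to g$.
\item[\textup{(c)}] The map $f$ is Thurston equivalent to an endomorphism if and only if it is tame and none of its return maps is obstructed.
\end{enumerate}
\end{theorem}

Thus the second dimension contributes no obstruction of its own, even though the return maps see only finitely many real surfaces in a four-manifold.

\begin{remark}
Thurston's theorem puts complex structures on the components of $D$. The difficulty is that convergent complex structures on a plane curve do not force the curve to converge in the plane. For example, $\PP^2$ can degenerate to $\PP(1,1,4)$ or to a cone while a curve in it stays smooth~\cite{Ma}. We exclude this using B\'ezout's theorem. Any two components of $f^{-n}(D)$ meet, and consequently any quantity that is locally constant along these curves takes a single value on almost all of them.
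\end{remark}

\begin{remark}
The theorem says nothing about maps with a return map of Latt\`es type, or about exceptional maps such as polynomial endomorphisms of $\CC^2$. Example~\ref{ex:pencil} shows that the algorithm can diverge for an exceptional map with unobstructed return maps.
\end{remark}

\begin{question}
For $n\ge3$, is a non-exceptional Thurston map of $\PP^n$ realized whenever the return maps on its periodic one-dimensional strata are unobstructed and not of Latt\`es type?
\end{question}

Several of our tools have precedents. Ultrapowers were applied to degenerating sequences of rational functions by Luo~\cite{Lu} and by Favre and Gong~\cite{FG}, and Ramadas~\cite{Ra} has interpreted Thurston obstructions tropically. The link between totally invariant valuations and good reduction is classical in one variable~\cite{FRL}. Lemma~\ref{lem:mass} is a simple case of the multiplicity estimates of Briend and Duval~\cite{BD}. Sun and Zhao~\cite{SZ1} use the units on the complements of the curves $f^{-n}(D)$ to study hyperbolicity. Our use of Milnor fibres follows Manetti~\cite{Ma}.

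Section~\ref{sec:examples} contains examples, and Section~\ref{sec:pullback} sets up the pull-back. The consequence of B\'ezout's theorem just mentioned is proved in Section~\ref{sec:majority}. We use it in Section~\ref{sec:torelli} to show that the abstract curves determine their embedding in the plane, and in Section~\ref{sec:compact} to show that the plane cannot degenerate unless the curves do. Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

\section{Examples of Thurston maps}\label{sec:examples}

\begin{example}[Symmetric squares]
Identify $\PP^2$ with $\Sym^2Q$, where $Q$ is a smooth conic. Let $F$ be a PCF branched covering of $Q$ with marked set $P$. Then $\Sym^2F$ is a tame Thurston map, where $D$ consists of $Q$ and its tangent lines at the points of $P$. It is non-exceptional if $F$ has no totally invariant finite set. Its return maps are iterates of $F$, so both alternatives of Theorem~\ref{thm:main} occur.
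\end{example}

\begin{example}[Exchanging a conic and a line]
Let $q=[x^2:y^2:z^2]$, and let $Q$ be the conic $X^2+Y^2+Z^2=2(XY+YZ+ZX)$. The coordinate lines are tangent to $Q$. Choose a fourth tangent $\ell$, and let $D$ be the union of $Q$ and these four lines. The preimage of $Q$ consists of the four lines $x\pm y\pm z=0$, and the preimage of $\ell$ is a conic $Q'$ tangent to all four.

Let $F:Q\to Q'$ be any orientation-preserving branched covering that sends the four tangency points on $Q$ to tangency points on $Q'$ and is branched only over the latter. Then
\[
f=q\circ\Sym^2F
\]
is a tame Thurston map. It exchanges $Q$ and $\ell$, and it sends a general tangent line of $Q$ to a conic. The return map on $Q$ is composed of $F$, the degree four map $Q'\to\ell$, and $F$ again. The hypotheses of Theorem~\ref{thm:main} hold if $F$ has a point of local degree at least three and every fibre of $F$ contains two unmarked points.
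\end{example}

\begin{example}[An exceptional map]\label{ex:pencil}
The endomorphism $g=[x^2:y^2:z^2+cxy]$ acts on the pencil of conics $u=z^2/xy$ by $u\mapsto(u+c)^2$; compare~\cite{DJ}. A homeomorphism $h_0$ of the $u$-sphere that is the identity near $0$ and $\infty$ lifts to a homeomorphism $h$ of $\PP^2$ fixing the ratio $x/y$. Choose $c$ and $h_0$ so that $F=(h_0+c)^2$ is an obstructed twist of $z^2+i$, as in~\cite{BN}. Then $g\circ h$ is a Thurston map, where $D$ consists of $xy=0$ and the members of the pencil over the post-critical set of $F$. Every component of $D$ has only two marked points, so no return map is obstructed. But Thurston's algorithm for $g\circ h$ covers the algorithm for $F$, so the cross-ratios of these members of the pencil degenerate. Here the base points of the pencil are totally invariant.
\end{example}

\section{Pulling back complex structures}\label{sec:pullback}

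From now on $(f,D)$ is a non-exceptional Thurston map, and we set
\[
\Gamma_n=f^{-n}(D),\qquad D=\Gamma_0\subsetneq\Gamma_1\subsetneq\Gamma_2\subsetneq\cdots.
\]

\begin{lemma}\label{lem:pullback}
For every marking $\phi$ there is a marking $\sigma\phi$, unique up to $\PGL_3$, such that $\phi\circ f\circ(\sigma\phi)^{-1}\in\End_d^2$.
\end{lemma}

\begin{proof}
The map $\phi\circ f$ is a branched covering that is unbranched off the algebraic curve $\phi(D)$. By Grauert and Remmert~\cite{GR}, its source carries a unique structure of normal projective surface for which the map is holomorphic. This surface is a topological manifold, so it is smooth by Mumford's theorem~\cite{Mu}. It is homeomorphic to $\PP^2$, so it is isomorphic to $\PP^2$ by Yau's theorem~\cite{Ya}. Let $\sigma\phi$ be an isomorphism. It acts trivially on homology because $d>0$, and it sends $D$ to a union of components of the preimage of $\phi(D)$.
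\end{proof}

For $m\ge n$ the set $\sigma^m\phi(\Gamma_n)$ is algebraic. We may therefore speak of the components of $\Gamma_n$, of their degrees and local intersection numbers, and of the singular points of $\Gamma_n$, which we call \emph{vertices}. These notions are topological and do not depend on $\phi$. A \emph{component} will mean a component of some $\Gamma_n$.

Over a smooth point of $\Gamma_n$, the map $f$ has the local form $(z^e,w)$. Conversely, if $\Gamma_{n+1}$ is smooth at $y$, then the local fundamental group of the complement of $\Gamma_n$ at $f(y)$ is virtually cyclic, whereas at a singular point it contains $\ZZ^2$. Hence
\begin{equation}\label{eq:sing}
\Sing\Gamma_{n+1}=f^{-1}(\Sing\Gamma_n),
\end{equation}
and $f$ restricts to an unramified covering between the smooth loci. In particular $f(\Sing D)\subset\Sing D$.

Let $\Tcal$ be the product of the Teichm\"uller spaces of the marked surfaces $\tilde C$, where $C$ runs over the components of $D$. These surfaces are hyperbolic by Lemma~\ref{lem:vertices} below. A marking $\phi$ determines a point $\rho(\phi)\in\Tcal$. Pulling back by the coverings $\tilde C\to\widetilde{f(C)}$ defines a map $\sigma_D:\Tcal\to\Tcal$ that does not increase the Teichm\"uller distance, and
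\[
\rho(\sigma\phi)=\sigma_D(\rho(\phi)).
\]

We use Thurston's theorem in its marked form~\cite{BCT}. A marked Thurston map of the sphere whose orbifold is not $(2,2,2,2)$ is equivalent to a rational function if and only if it is unobstructed. In that case its pull-back map has a unique fixed point, which attracts every orbit. Every component of $D$ is preperiodic, so we obtain the following.

\begin{lemma}\label{lem:thurston}
If no return map is obstructed or of Latt\`es type, then $\sigma_D$ has a unique fixed point $\tau_*$, and $\sigma_D^n\to\tau_*$ uniformly on compact sets.
\end{lemma}

We also need some standard facts about equisingularity~\cite{GLS,LR,Ti}. The reduced plane curves of a given degree, with a given number of singular points of each topological type, form a locally closed algebraic set $\Scal$. A deformation of a plane curve germ with constant Milnor number has constant topological type. Finally, for $B'$ near $B$ in $\Scal$ there are homeomorphisms $\kappa_{B'}$ of $\PP^2$, depending continuously on $B'$, with $\kappa_{B'}(B)=B'$ and $\kappa_B=\id$.

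\begin{lemma}\label{lem:continuity}
Let $G$ be an endomorphism whose branch locus lies in a reduced curve $B$. Let $\kappa_j\to\id$ be homeomorphisms of $\PP^2$ such that $B_j=\kappa_j(B)$ is algebraic.
\begin{enumerate}
\item[\textup{(a)}] There are endomorphisms $G_j\to G$ with branch locus in $B_j$.
\item[\textup{(b)}] For any such $G_j$ and all large $j$, we have $G_j=\kappa_j\circ G\circ\tilde\kappa_j^{-1}$ for homeomorphisms $\tilde\kappa_j\to\id$.
\end{enumerate}
Consequently every path of markings has a continuous pull-back.
\end{lemma}

\begin{proof}
(a) We have $B_j\to B$ in $\Scal$. The curves $B'\in\Scal$ that contain the branch locus of no endomorphism $\epsilon$-close to $G$ form a semi-algebraic set. By the curve selection lemma, it suffices to deform $G$ along a holomorphic disc $(B_t)_{t\in\DD}$ in $\Scal$ with $B_0=B$.

This family is topologically trivial, so $G$ extends to a normal finite cover $\mathcal Y\to\PP^2\times\DD$ branched over it. Each fibre $Y_t$ is reduced, and smooth away from the finitely many points over $\Sing B_t$. Its normalization is $\PP^2$, by the proof of Lemma~\ref{lem:pullback}. The general fibre is normal, so $\chi(\Ocal_{Y_t})=1$ for all $t$, and this forces every fibre to be normal. Thus $\mathcal Y\cong\PP^2\times\DD$ near $t=0$, as required.

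(b) The maps $\kappa_j^{-1}\circ G_j$ and $G$ are uniformly close, and both are coverings over the complement of $B$. Over a large compact subset of that complement they are therefore isomorphic by a map close to the identity. The isomorphism extends to the completed covers, and it stays close to the identity because $G$ is finite.

For the last assertion, normalize pull-backs by their values at four points. By (a) and (b), this gives continuous local sections of the $\PGL_3$-torsor of pull-backs.
\end{proof}

\section{Almost every component}\label{sec:majority}

For $x\in\PP^2$, let $\nu_{n,x}$ be the probability measure on $f^{-n}(x)$ that gives a point $y$ the mass $d^{-2n}\deg_y(f^n)$.

\begin{lemma}\label{lem:mass}
For every $\epsilon>0$ there is a constant $c$ such that
\[
\nu_{n,x}(\Sigma)\le\epsilon+c\,d^{-2n}\,\#\Sigma
\]
for all $x$, all $n$ and all finite sets $\Sigma$.
\end{lemma}

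\begin{proof}
The open sets $f^n(\PP^2\setminus D)$ increase and cover $\PP^2$. So there is an integer $l$, fixed from now on, with
\begin{equation}\label{eq:l}
f^l(\PP^2\setminus D)=\PP^2.
\end{equation}
A random backward orbit thus leaves $D$ within $l$ steps with probability at least $d^{-2l}$. After that it never returns to $D$ and meets no further ramification. Choose $a$ with $(1-d^{-2l})^a<\epsilon$. Outside a set of mass $\epsilon$, the local degree of $f^n$ is then at most $d^{2al}$.
\end{proof}

Let $A$ be a component, and let $E$ be a component of $f^{-n}(A)$ along which $f^n$ has multiplicity $e$. The weights
\[
w_{n,A}(E)=\frac{e\deg E}{d^n\deg A}
\]
define a probability measure on the components of $f^{-n}(A)$. We say that a property holds for \emph{almost every} component if its $w_{n,A}$-measure tends to $1$ for every component $A$ of $D$. The same is then true for every component $A$, because
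\begin{equation}\label{eq:convex}
w_{n+m,A}=\sum_{A'}w_{m,A}(A')\,w_{n,A'}.
\end{equation}

\begin{lemma}[Majority Lemma]\label{lem:majority}
Suppose that labels are attached to some of the components. Suppose that for every $n$, and for all but at most $c\,d^n$ vertices $y$ of $\Gamma_n$, the components of $\Gamma_n$ through $y$ are all labelled and have the same label. Then there is one label that is carried by almost every component. The rate of convergence depends only on $f$ and $c$.
\end{lemma}

\begin{proof}
Let $A\ne B$ be components of $\Gamma_1$. The intersection cycle of the pull-backs of $A$ and $B$ by $f^n$ is the pull-back of the cycle $A\cdot B$. Normalized to have mass one, it is a convex combination of the measures $\nu_{n,x}$ with $x\in A\cap B$. By Lemma~\ref{lem:mass}, it gives the excluded vertices of $\Gamma_{n+1}$ a mass $\eta_n$ that tends to zero.

By B\'ezout's theorem, a pair of components $(E,E')$ contributes to this cycle a mass of exactly $w_{n,A}(E)\,w_{n,B}(E')$. Unless $E$ and $E'$ have the same label, all of this mass lies on excluded vertices. So independently chosen $E$ and $E'$ have the same label with probability at least $1-\eta_n$. Hence for large $n$ a single label has measure at least $1-2\eta_n$ for both $w_{n,A}$ and $w_{n,B}$.

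This majority label is therefore the same for all components of $\Gamma_1$. By~\eqref{eq:convex} with $m=1$, it is also independent of $n$.
\end{proof}

A fixed component contains $O(d^n)$ vertices of $\Gamma_n$, since $\deg\Gamma_n=O(d^n)$. By leaving finitely many components unlabelled, we see in particular that almost every component lies outside a given finite set.

\begin{lemma}\label{lem:vertices}
\textup{(a)} For every component $A$ of $D$, the surface $A\setminus\Sing D$ has negative Euler characteristic.

\textup{(b)} Suppose that a property holds for almost every component. Then every component $C$ has infinitely many points that lie on other components with this property.
\end{lemma}

\begin{proof}
(a) The curve $D$ is singular, since the complement of a smooth curve has finite fundamental group. As $D$ is connected, $A$ contains a vertex $x$. If the Euler characteristic were non-negative, then every component of $f^{-n}(A)$ would be a sphere with at most two points over $\Sing D$. Then $f^{-n}(x)$ would have $O(d^n)$ points, contrary to Lemma~\ref{lem:mass}.

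(b) For large $n$, the covering $C\setminus\Sing\Gamma_n\to f^n(C)\setminus\Sing D$ has degree $d^n\deg C/\deg f^n(C)$. By (a), the curve $C$ contains at least $c\,d^n$ vertices of $\Gamma_n$ for some $c>0$. Except for the singular points of $C$ itself, they all lie on other components. The components of $\Gamma_n$ that lack the property have total degree $o(d^n)$, so they account for only $o(d^n)$ of these vertices.
\end{proof}

\section{The curves determine the plane}\label{sec:torelli}

Fix a non-principal ultrafilter on $\mathbb N$, and let $\KK$ be the corresponding ultrapower of $\CC$. It is an algebraically closed field. Suppose that we are given markings $\phi^j$ and integers $n_j\to\infty$. For each $i\in\ZZ$, the targets of the markings $\sigma^{n_j+i}\phi^j$ define a projective plane $X_i$ over $\KK$. The holomorphic maps between these targets define morphisms of degree $d$,
\[
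\cdots\longrightarrow X_{i+1}\xrightarrow{\ G\ }X_i\xrightarrow{\ G\ }X_{i-1}\longrightarrow\cdots.
\]
Every component $E$ defines an irreducible curve in every $X_i$, which we again call $E$. We write $P_E$ for an equation of this curve and $\tilde E$ for its normalization. By \L o\'s's theorem, all degrees, multiplicities and intersection numbers are those of $f$. We call this the \emph{tower} of $(\phi^j,n_j)$.

Suppose that $\rho(\phi)=\rho(\phi')$. Then $\phi'\circ\phi^{-1}$ is isotopic on $\phi(D)$, relative to the vertices, to a homeomorphism $\theta_0$ that is holomorphic on the normalization. Lifting the isotopy gives homeomorphisms
\[
\theta_m:\sigma^m\phi(\Gamma_m)\longrightarrow\sigma^m\phi'(\Gamma_m)
\]
of the same kind. They intertwine the two runs of Thurston's algorithm.

\begin{proposition}\label{prop:torelli}
For every $N$ there is an $m_0$ with the following property. If $\rho(\phi)=\rho(\phi')$ and $m\ge m_0$, then $\theta_m$ agrees on $\sigma^m\phi(\Gamma_N)$ with a projective transformation.
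\end{proposition}

\begin{proof}
If not, take counterexamples with $m\to\infty$ and form their two towers. At level zero we get planes $X$ and $X'$. For each component $E$ we get the graph $\hat E\subset X\times X'$ of $\theta$. A vertex $y$ determines one point of $X\times X'$, which lies on $\hat E$ whenever $y\in E$. It suffices to show that all the $\hat E$ lie in the graph of one projective transformation.

\Step{1}{A correspondence.}
Given a bihomogeneous form $\Phi$, label $E$ according to whether $\Phi$ vanishes on $\hat E$. Two different labels can meet only at a zero of $\Phi$ on a curve where $\Phi$ is not identically zero. In $\Gamma_n$ there are $O(d^n)$ such points. By the Majority Lemma, $\Phi$ vanishes either on almost every $\hat E$ or on almost none.

The forms of the first kind therefore generate a prime ideal. It defines an irreducible variety $Z\subset X\times X'$ that contains almost every $\hat E$ and dominates both factors.

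\Step{2}{It is a surface.}
For components $A\ne B$, let $u=P_A^{\deg B}/P_B^{\deg A}$, and let $u'$ be the corresponding function on $X'$. For $E\ne A,B$, the functions $u$ and $u'$ have the same divisor on $\tilde E$, so $u/u'$ is constant on $\hat E$. Label $E$ by this constant. The labels agree at every vertex outside $A\cup B$, so $u/u'$ is constant on $Z$.

The functions $u$ generate a field of transcendence degree two. Otherwise every component would lie in a fibre of a single pencil. Each component would then contain only finitely many vertices, contrary to Lemma~\ref{lem:vertices}(b). So the function fields of $X$ and $X'$ are algebraic over a common subfield of $\KK(Z)$, and $\dim Z=2$.

\Step{3}{It is the graph of a linear map.}
We use Mumford's intersection pairing~\cite{Mu} on the normalization of $Z$. Let $H$ and $H'$ be the pull-backs of the two line classes. Take distinct components $A_1,\ldots,A_r$ and set
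\[
\Xi_a=\sum_E \frac{w_{n,A_a}(E)}{\deg E}\,\hat E,
\]
where the sum is over those $E$ for which $\hat E$ lies in $Z$ but not in its singular locus. As $n\to\infty$, both $\Xi_a\cdot H$ and $\Xi_a\cdot H'$ tend to $1$.

The projection $Z\to X$ is \'etale outside a fixed curve of $X$, and this curve contains $O(d^n)$ vertices. At every other vertex, the local intersection number of $\hat E$ and $\hat E'$ equals that of $E$ and $E'$. So Lemma~\ref{lem:mass} gives $\Xi_a\cdot\Xi_b\ge1-o(1)$ for $a\ne b$.

Effective classes of bounded degree with respect to the ample class $H+H'$ form a bounded set. Hence $\Xi_a^2\ge-c$, with $c$ independent of $r$ and $n$. The average $\Xi$ of the $\Xi_a$ thus satisfies
\[
\Xi^2\ge1-\frac{1+c}{r}-o(1),\qquad \Xi\cdot(H+H')\le2.
\]
Letting first $n$ and then $r$ tend to infinity, the Hodge index theorem gives $(H+H')^2\le4$. Each of $H^2$, $H\cdot H'$ and $H'^2$ is a positive integer, so all three equal $1$. This says that $Z$ is the graph of a birational map of degree one.

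Finally, by Lemma~\ref{lem:vertices}(b), every $\hat C$ has infinitely many points in $Z$. So it lies in $Z$.
\end{proof}

\section{The plane does not degenerate}\label{sec:compact}

The following proposition is the heart of the paper.

\begin{proposition}\label{prop:compact}
Assume that $\sigma_D$ has a fixed point. Let $\phi^j$ be markings such that the points $\rho(\phi^j)$ lie in a compact subset of $\Tcal$, and let $n_j\to\infty$. After passing to a subsequence and applying projective transformations, the curves $\sigma^{n_j}\phi^j(D)$ converge to a curve in the same stratum $\Scal$.
\end{proposition}

\begin{proof}
Form the tower of $(\phi^j,n_j)$. The classes of bounded sequences form a henselian valuation ring $O\subset\KK$ with residue field $\CC$ and divisible value group. We write the valuation multiplicatively as $|\cdot|$, and a bar denotes reduction.

The points $\sigma_D^m\rho(\phi^j)$ lie in one compact set for all $m$ and $j$. Their marked Riemann surfaces, and all covers of these of a fixed topological type, therefore converge along the ultrafilter. Thus at every level, each $\tilde E$ has a smooth model over $O$ in which the \emph{marked points}, meaning the points over vertices, lie in distinct residue discs. The maps between these curves extend to finite maps of models that are \'etale away from the marked points.

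Let $|u|_E$ be the Gauss valuation of a rational function $u$ on this model. On a residue disc where $u$ has no pole we have $|u|\le|u|_E$. Equality holds if $u$ also has no zero there.

\Step{1}{A valuation on the plane.}
Fix a level $X=X_i$, and let $u$ be a quotient of two non-zero forms of equal degree. Label $E$ by $|u|_E$, unless one of the two forms vanishes on $E$. At a vertex $y$, all the labels equal $|u(y)|$, unless some branch through $y$ has a zero of one of the forms in its residue disc. There are at most $c\,d^n$ such vertices in $\Gamma_n$, where $c$ depends only on the degree of $u$. By the Majority Lemma there is a value $|u|_V$ with
\begin{equation}\label{eq:V}
|u|_E=|u|_V\quad\text{for almost every $E$.}
\end{equation}
The rate of convergence depends on the degree of $u$, but not on $u$ or on $i$. It follows from~\eqref{eq:V} that $|\cdot|_V$ is a valuation on $\KK(X)$ extending that of $\KK$.

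Let $R$ be the homogeneous coordinate ring of $X$. Fix a linear form $x$ and put $|Q|=|Q/x^{\deg Q}|_V$ for a form $Q$. Let $R^\circ$ be the graded ring spanned by the forms with $|Q|\le1$. Its reduction $\bar R$ is a domain. We scale each equation $P_E$ so that $|P_E|=1$.

\Step{2}{The valuation is totally invariant.}
Let $R'$ and $V'$ be the objects at level $i+1$. The map $G$ pushes $w_{n+1,A}$ forward to $w_{n,A}$, so $|G^*u|_{V'}=|u|_V$. We may therefore choose a homogeneous lift of $G$ for which $G^*:R\to R'$ preserves norms.

Let $u'\in\KK(X_{i+1})$ satisfy $|u'|_{V'}\le1$. If $E'$ lies over $E$, then $w_{n+1,A}(E')\ge d^{-2}w_{n,A}(E)$. So for almost every $E$, \emph{all} the components $E'$ over $E$ satisfy $|u'|_{E'}\le1$. Evaluate the characteristic polynomial of $u'$ over $\KK(X)$ at a point of $E$ in a general residue disc. We find that its coefficients $a$ satisfy $|a|_E\le1$, and hence $|a|_V\le1$. In homogeneous terms:
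\begin{equation}\label{eq:integral}
\text{\parbox{.8\textwidth}{if $Q'\in R'^\circ$ has degree divisible by $d$, then its characteristic polynomial has coefficients in $G^*R^\circ$.}}
\end{equation}
The same holds for the iterates of $G$.

\Step{3}{Metrics on the curves.}
Let $C\ne E$ be components, let $Q\in R^\circ$ be a form, and put $u=Q^{\deg E}/P_E^{\deg Q}$. We claim that $|u|_C\le1$.

By~\eqref{eq:V} and Lemma~\ref{lem:vertices}(b), there are infinitely many vertices $y\in C\setminus E$ that lie on a component $B$ with $|u|_B\le1$. The poles of $u$ on $\tilde B$ are marked points over $E$. They are therefore not in the residue disc of a branch at $y$, and so $|u(y)|\le1$. But $|u(y)|=|u|_C$ for all but finitely many of these $y$. This proves the claim.

Extending $\Ocal(1)$ to the model of $\tilde C$ gives a metric $\|\cdot\|$ on its restriction to $\tilde C$, unique up to a constant factor. For a form $Q$, let $\|Q\|_C$ be the maximum of $\|Q\|$ on $\tilde C$. It is attained throughout every residue disc in which $Q$ has no zero. By the claim, we can scale the metric so that
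\begin{equation}\label{eq:metric}
\|P_E\|_C=1\ \text{ for all $E\ne C$},\qquad \|Q\|_C\le|Q|\ \text{ for all $Q$}.
\end{equation}
The form $G^*P_E$ is a unit times a product of equations of components. Hence $G^*$ respects these metrics.

\Step{4}{There are no base points.}
Let $\beta$ be a marked point over a vertex $y$. We claim that some $Q\in R^\circ$ of positive degree has $\|Q(\beta)\|=1$.

By~\eqref{eq:l}, the vertex $y$ has a preimage under $G^l$ outside $D$. Let $\beta'$ be a branch at this preimage that lies over $\beta$, and let $A$ be a component of $D$. Then $Q'=P_A^{d^l}$ has no zero in the residue disc of $\beta'$, so $\|Q'(\beta')\|=1$. Evaluate at $\beta'$ the monic equation for $Q'$ given by~\eqref{eq:integral}. By the ultrametric inequality, one of its lower coefficients $Q$ has $\|Q(\beta)\|=1$. This proves the claim, and the degree of $Q$ is bounded in terms of $f$ alone.

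Together with~\eqref{eq:metric}, the claim shows that all branches through a vertex induce the same metric at that vertex.

Fix distinct components $C_0,C_1$ of $\Gamma_1$. Let $s_0$ and $s_1$ be powers of $P_{C_0}$ and $P_{C_1}$. Let $s_2$ be a general $\CC$-linear combination of powers of the forms just found for the vertices in $C_0\cap C_1$. We can arrange that $s_0,s_1,s_2$ have a common degree $k$ that does not depend on $i$. They have no common zero in $X$, and
\begin{equation}\label{eq:bpf}
\max(\|s_0\|,\|s_1\|,\|s_2\|)=1\quad\text{at every point of every $\tilde E$.}
\end{equation}
They define a finite morphism $\pi:X\to\PP^2$ of degree $k^2$.

\Step{5}{A model with integral special fibre.}
Let $S=\KK[s_0,s_1,s_2]$ and $S^\circ=O[s_0,s_1,s_2]$, and let $R^{(k)}$ be the $k$th Veronese subring of $R$. On the reduction of $\tilde C_0$, the form $\bar s_0$ vanishes and $\bar s_1/\bar s_2$ is non-constant. Since $\bar R$ is a domain and $\bar s_0\ne0$, the three reductions are algebraically independent. So $V$ restricts to the Gauss valuation of $\PP^2$. We claim that it is the only extension.

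Let $V=V_1,V_2,\ldots$ be the extensions, let $|\cdot|_a$ be the corresponding norms on $R^{(k)}$, and let $N_a$ be the residue degrees. The value group is divisible and the residue characteristic is zero, so $\sum N_a=k^2$; see~\cite{EP}. By weak approximation there is a form $T\in R^{(k)}$ whose characteristic polynomial $\Psi$ has coefficients in $S^\circ$ and separable reduction $\prod_a\bar\Psi_a$. Here $\bar\Psi_a$ is the minimal polynomial of the residue of $T$ at $V_a$. Let $\Delta$ be the discriminant of $\Psi$. Adjoining $T$ gives a finite \'etale cover of the open set $\Delta\ne0$ in $\PP^2_O$. Its generic fibre is open in $X$, and its special fibre is a disjoint union of irreducible surfaces $W_a$, one for each $V_a$.

By~\eqref{eq:V} we may choose a component $E$ with $\|s_0\Delta\|_E=1$. By~\eqref{eq:bpf}, the reduction of $\pi(E)$ is an irreducible curve $Y$, and $Y$ is not contained in $\bar s_0\bar\Delta=0$. Put $P=P_E^k$. Its norm $\Nm P\in S$ vanishes exactly on $\pi(E)$. Evaluate it at a point of the line $s_0=0$ with general reduction. The fibre of $\pi$ over this point lies in $C_0$, and $\|P\|=1$ on it. So $\Nm P$ has Gauss norm one, which means that
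\begin{equation}\label{eq:mean}
\prod_a|P|_a^{N_a}=1,
\end{equation}
and its reduction vanishes exactly on $Y$.

Let $p_a$ be the residue at $V_a$ of a scalar multiple of $P$ of norm one. It is regular on $W_a$, and $\Nm p_a$ is a homogeneous rational function of positive degree. We observe that
\begin{equation}\label{eq:one}
\text{if $\Nm p_a$ vanishes on $Y$, then $a=1$.}
\end{equation}
Indeed, $p_a$ then has a zero on $W_a$. By Hensel's lemma this lifts to a zero of $P$, that is, to a point of $E$ that reduces into $W_a$. But a lift $\Psi_1$ of $\bar\Psi_1$ satisfies $|\Psi_1(T)|<1$, so $\|\Psi_1(T)\|_E<1$ by~\eqref{eq:metric}. Hence the point reduces into $W_1$.

Let $I$ be the set of indices $a$ for which $|P|_a$ is smallest. By the theory of Newton polygons, $\prod_{a\in I}\Nm p_a$ is the reduction of a scalar multiple of $\Nm P/b$, where $b\in S$ is a coefficient of the characteristic polynomial of $P$. It has positive degree, so it has zeros, and these can only lie on $Y$. By~\eqref{eq:one} we get $1\in I$. Since $|P|_1=1$, equation~\eqref{eq:mean} forces $|P|_a=1$ for all $a$. The characteristic polynomial of $P$ thus has coefficients in $S^\circ$. So each $\Nm p_a$ is a non-constant polynomial dividing $\overline{\Nm P}$, and it vanishes on $Y$. Now~\eqref{eq:one} shows that $V$ is the only extension.

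It follows that the powers $T^m$ with $0\le m<k^2$ are orthonormal over $S$. Since $\Delta R^{(k)}\subset\bigoplus_m ST^m$, each graded piece of $R^{(k)}$ has an orthonormal basis, and $\bar R^{(k)}$ is a finite module over $\CC[\bar s_0,\bar s_1,\bar s_2]$. Thus
\[
\Xcal_i=\operatorname{Proj}\,(R^\circ)^{(k)}
\]
is a flat projective model of $X_i$, finite over $\PP^2_O$. Its special fibre $\bar X_i$ is integral and has the Hilbert polynomial of $(\PP^2,\Ocal(k))$. By~\eqref{eq:integral}, the map $G$ extends to a finite morphism $\Xcal_{i+1}\to\Xcal_i$. By~\eqref{eq:metric} and~\eqref{eq:bpf}, each map $\tilde E\to X_i$ extends to the models. Let $\bar D\subset\bar X_i$ be the ample divisor cut out by the equation of $D$.

\Step{6}{The special fibre is a plane.}
A flat algebra of finite type over a valuation ring is finitely presented. So any finitely many of the $\Xcal_i$, together with the maps $G$ and $\pi$ and the equation of $D$, are defined over a finitely generated $\CC$-subalgebra of $O$. Restrict them to a general holomorphic disc through the point given by the residue map. We obtain families over $\DD$ with the same special fibres, whose other fibres are planes on which $G$ is unbranched off $D$. The total spaces are normal, because the special fibres are reduced. We use these families for all local arguments in this step.

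By purity of the branch locus, $\bar\pi:\bar X_i\to\PP^2$ is \'etale outside a curve $\bar\Theta_i=0$ of degree at most $3k(k-1)$. This bound does not depend on $i$.

\smallskip
\emph{(i) Every $x\in\bar D$ has a smooth preimage in some $\bar X_{i+n}$.} Lift $x$ to a point $z$ of $\tilde A$, where $A$ is a component of $D$. Take $z$ to be marked if its residue disc contains a marked point. The preimages of $z$ on the normalized components of $G^{-n}(A)$ then lie in distinct residue discs. Weight them by multiplicity, so that those on $\tilde E$ have total weight $w_{n,A}(E)$.

Let $\Theta\in S^\circ$ lift $\bar\Theta_{i+n}$. By the uniformity in~\eqref{eq:V}, the components with $\|\Theta\|_E<1$ have total weight $o(1)$. On the other components, $\Theta$ has zeros in only $O(d^n)$ residue discs. By Lemma~\ref{lem:mass}, the preimages in these discs also have total weight $o(1)$. So for large $n$ some preimage has $\|\Theta\|=1$, and its reduction is a smooth point.

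\smallskip
\emph{(ii) The surface $\bar X_i$ is normal.} Let $y$ be a smooth preimage of $x$. The trace makes the analytic local ring of the total space at $x$ a direct summand of the local ring at $y$. This remains true on the special fibres, and a direct summand of a regular local ring is normal. So $\bar X_i$ is normal along $\bar D$. Since $\bar D$ is ample, $\bar X_i$ has only finitely many singular points.

Let $H$ be the preimage under $\bar\pi$ of a general line. It is a smooth curve of genus $\gamma=(k-1)(k-2)/2$ with $H^2=k^2$. Hence $K\cdot H=-3k<0$, and the normalization $\bar X_i^\nu$ has $h^2(\Ocal)=0$. Therefore
\[
1\ge\chi(\Ocal_{\bar X_i^\nu})=1+\operatorname{length}\bigl(\Ocal_{\bar X_i^\nu}/\Ocal_{\bar X_i}\bigr),
\]
which proves (ii).

A normal cover is smooth over the smooth points of its branch curve. So the number of singular points of $\bar X_i$ is bounded independently of $i$.

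\smallskip
\emph{(iii) The surface $\bar X_i$ is smooth.} Let $M_x$ be the Milnor fibre at a point $x\in\bar X_i$. It has the homotopy type of a $2$-complex, and $b_1(M_x)=0$ by~\cite{GS}. So $\chi(M_x)=1+\mu_x$ with $\mu_x\ge0$. We have $\chi(\bar X_i)+\sum_x\mu_x=3$. The Betti numbers $b_1$ and $b_3$ of $\bar X_i$ are at most the first Betti number of a resolution, which is at most $2\gamma$. Hence $\sum_x\mu_x\le4\gamma$ at every level.

Suppose that $x\notin\bar D$, and let $y\in\bar X_{i+n}$ be a preimage of local degree $e$. Then $M_y\to M_x$ is an unramified covering of degree $e$, so
\[
1+4\gamma\ge\chi(M_y)=e\,\chi(M_x)\ge e.
\]
Thus $x$ has at least $d^{2n}/(1+4\gamma)$ preimages, and for large $n$ one of them is smooth. For this $y$ we have $\chi(M_y)=1$, so $e=1$ and $x$ is smooth.

Suppose that $x\in\bar D$. By (i), there is a finite surjection onto $M_x$ from the contractible Milnor fibre at a smooth point. So $\pi_1(M_x)$ is finite, and by transfer both $M_x$ and its universal cover are rationally acyclic. Comparing Euler characteristics shows that $M_x$ is simply connected, and hence contractible. The link of $x$ is therefore an integral homology sphere. Its fundamental group is finite, because $x$ is the image of a smooth point. So $x$ is either smooth or an $E_8$ singularity. The latter has Milnor number $8$, while $\mu_x=0$. This proves (iii).

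\smallskip
A smooth specialization of $\PP^2$ is $\PP^2$, and $O$ is strictly henselian. Hence $\Xcal_0\cong\PP^2_O$. We use this isomorphism to choose coordinates on the targets of the markings $\sigma^{n_j}\phi^j$.

\Step{7}{The limit is equisingular.}
In these coordinates, the normalization maps $\tilde E\to\PP^2$ of the complex curves converge along the ultrafilter to non-constant holomorphic maps, and distinct marked points have distinct limits on $\tilde E$. The limit curves $\bar E$ are distinct, by~\eqref{eq:metric}. We use the fact that an isolated intersection of two holomorphic discs in a surface persists under perturbation.

Suppose that the limit map $\tilde C\to\bar C$ has degree at least two. By Lemma~\ref{lem:vertices}(b), there is a smooth point $y$ of $C$ that lies on another component $B$ and whose limit $\bar y$ is a smooth point of $\bar C$ and not a critical value. Two disjoint discs in $\tilde C$ then converge to the same disc through $\bar y$. A small disc in $\tilde B$ about a branch at $y$ meets both of them. But this disc contains only one marked point, so it meets $C$ only at $y$. Hence $C$ has two branches at $y$, a contradiction.

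So the limit $\bar D$ is reduced, and its components have the same degrees and geometric genera as those of $D$. The same persistence argument shows that two points of the limiting normalization have the same image in $\bar D$ only if they are marked points over the same vertex. Thus distinct vertices have distinct limits, and the number $r$ of branches at each vertex is preserved.

The total $\delta$-invariant is preserved by the genus formula, and $\delta$ is upper semicontinuous. So each vertex keeps its $\delta$-invariant, and $\bar D$ has no other singular points. The Milnor numbers $2\delta-r+1$ are therefore preserved, and $\bar D\in\Scal$. A limit along the ultrafilter is the limit of a subsequence, so the proof is complete.
\end{proof}

\section{Proof of the characterization theorem}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. If $g$ realizes $f$, then $\chi_0$ and $\chi_p$ give a Thurston equivalence between a return map of period $p$ and a rational function. So no return map is obstructed. This gives the ``only if'' parts of (a) and (c). For the rest of the section we assume that no return map is obstructed, and we let $\tau_*$ be the fixed point of Lemma~\ref{lem:thurston}.

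\Step{1}{A marking over the fixed point.}
Let $\phi^j$ and $n_j$ be as in Proposition~\ref{prop:compact}, and let $\bar D$ be the limit curve. By the local triviality of $\Scal$, we can write
\begin{equation}\label{eq:omega}
\sigma^{n_j}\phi^j=\kappa_j\circ\omega_j,\qquad\kappa_j\to\id,\qquad\omega_j(D)=\bar D.
\end{equation}
The Teichm\"uller distance between $\rho(\omega_j)$ and $\rho(\sigma^{n_j}\phi^j)$ tends to zero, so $\rho(\omega_j)\to\tau_*$. These points lie in a single orbit of the mapping class group, and such an orbit is closed and discrete. Hence $\rho(\omega_j)=\tau_*$ for large $j$.

\Step{2}{Existence.}
Let $\omega$ be a marking with $\rho(\omega)=\tau_*$, and choose $N$ with $\deg\Gamma_N>2d$. Apply Proposition~\ref{prop:torelli} to $\omega$ and $\sigma\omega$. We can then normalize the markings $\chi_m=\sigma^m\omega$, one after another, so that $\theta_m$ is the identity on $\chi_m(\Gamma_N)$ for all $m\ge m_0$. In particular these markings are all isotopic on $\Gamma_N$.

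The relation $\theta_m\circ g_m=g_{m+1}\circ\theta_{m+1}$ shows that $g_m$ and $g_{m+1}$ agree on a curve of degree greater than $2d$. Two elements of $\End_d^2$ that agree on such a curve are equal. So $g=g_m$ is independent of $m\ge m_0$, and $g$ realizes $f$. This proves (a).

\Step{3}{Uniqueness.}
Suppose that $g'$ also realizes $f$, by markings $\chi'_m$. Then $\rho(\chi_0')$ is fixed by $\sigma_D$, so it equals $\tau_*$. Apply Proposition~\ref{prop:torelli} to $\omega$ and $\chi'_0$. For large $m$, the map $\theta_m$ agrees on $\chi_m(\Gamma_N)$ with a projective transformation $\lambda_m$. On $\chi_m(D)$, the holomorphic maps $\theta_m$ and $\theta_{m+1}$ are isotopic, hence equal. Since $D$ is not a line, $\lambda_m=\lambda_{m+1}$. As in Step~2, this transformation conjugates $g$ to $g'$.

\Step{4}{Convergence.}
Write $B=\chi_m(D)$ for $m\ge m_0$. The vertices of the curves $g^{-n}(B)$ are Zariski dense, by Lemma~\ref{lem:vertices}. Enlarging $N$ and $m_0$, we may assume that four vertices of $\Gamma_N$ have images in general position.

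Let $\phi^j$ and $n_j$ be as in Proposition~\ref{prop:compact}, and fix $m\ge\max(m_0,N)$. Apply Step~1 with $n_j-m$ in place of $n_j$. There are only finitely many covers of given degree of the complement of $\bar D$. So along a subsequence, the first $m+1$ endomorphisms in Thurston's algorithm for $\omega_j$ can be taken independent of $j$. By Lemma~\ref{lem:continuity}, applied to~\eqref{eq:omega}, we can normalize so that
\[
\sigma^{n_j}\phi^j=\kappa_j'\circ\sigma^m\omega_j,\qquad
\sigma^{n_j+1}\phi^j=\kappa_j''\circ\sigma^{m+1}\omega_j,
\]
with $\kappa_j',\kappa_j''\to\id$. By Proposition~\ref{prop:torelli}, we may further assume that $\sigma^m\omega_j$ and $\sigma^{m+1}\omega_j$ are isotopic to $\chi_m$ on $\Gamma_N$. As in Step~2, the endomorphism relating these two markings is then $g$.

Every subsequence has a further subsequence of this kind. So for large $j$ we may normalize the markings $\sigma^{n_j}\phi^j$ and $\sigma^{n_j+1}\phi^j$ to agree with $\chi_m$ at the four chosen vertices. With this normalization, the curves $\sigma^{n_j}\phi^j(D)$ converge to $B$ and the corresponding endomorphisms converge to $g$. Taking the $\phi^j$ all equal proves (b).

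\Step{5}{Thurston equivalence.}
Suppose that $f$ is tame. By Lemma~\ref{lem:continuity}, a path from a marking to its pull-back extends to a path of markings $(\phi_t)_{t\ge0}$ with $\phi_{t+1}=\sigma\phi_t$. For large $t$ we normalize $\phi_t$ at the four vertices. By Step~4, as $t\to\infty$,
\[
B_t=\phi_t(D)\longrightarrow B,\qquad g_t=\phi_t\circ f\circ\phi_{t+1}^{-1}\longrightarrow g.
\]
The markings $\xi_t=\kappa_{B_t}^{-1}\circ\phi_t$ then form an isotopy of homeomorphisms of pairs $(\PP^2,D)\to(\PP^2,B)$.

Fix a large $t$. By Lemma~\ref{lem:continuity}(b), we have $g_t=\kappa_{B_t}\circ g\circ\tilde\kappa^{-1}$ with $\tilde\kappa$ close to the identity. Put $\psi=\tilde\kappa^{-1}\circ\phi_{t+1}$, so that
\[
\xi_t\circ f=g\circ\psi.
\]
The set $\psi(D)$ is a union of components of $g^{-1}(B)$ and is close to $B$, so it equals $B$. Thus $\psi\circ\xi_{t+1}^{-1}=\tilde\kappa^{-1}\circ\kappa_{B_{t+1}}$ is a homeomorphism of the pair $(\PP^2,B)$ close to the identity. The homeomorphism group of a compact polyhedral pair is locally contractible~\cite{Si}. So $\psi$ is isotopic to $\xi_{t+1}$, and hence to $\xi_t$, as a map of pairs. This proves (c), and completes the proof of Theorem~\ref{thm:main}.\qed

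\end{document}
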